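\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Holant}{\operatorname{Holant}}
\newcommand{\PlH}{\operatorname{Pl-Holant}}
\newcommand{\PlCSP}{\operatorname{Pl-\#CSP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\tp}{^{\mathsf T}}

\begin{document}
\title{\bf Planar Holant$^c$ Over the Boolean Domain Has a Dichotomy with an Undecidable Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
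\maketitle

\begin{abstract}
We classify planar Holant$^c$ problems for all finite sets of complex-valued Boolean signatures, with no symmetry assumption. Each problem is \#P-hard, or tractable on all graphs, or solvable by matchgates, or a member of a further family that we identify. This family lies in $\FP^{\NP}$, and in FP whenever the signature set is closed under reversing the order of arguments. We also show that matchgates are universal for every planar Holant problem containing a non-degenerate symmetric ternary signature outside three exceptional forms. The case of ternary equality is the planar \#CSP theorem of Cai and Fu. Finally, unless $\FP=\#\mathrm P$, it is undecidable whether a given finite set of Boolean signatures has a polynomial-time planar Holant$^c$ problem.
\end{abstract}

\section{Introduction}

Perfect matchings of a planar graph can be counted in polynomial time by the Fisher--Kasteleyn--Temperley (FKT) algorithm, although the problem is \#P-hard on general graphs. Valiant's holographic algorithms~\cite{Val} transfer this saving to other problems, by changing basis and then simulating each local constraint with a matchgate. How much of the computational advantage of planarity is explained in this way?

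For Boolean counting constraint satisfaction problems (\#CSP), Cai and Fu~\cite{CF} proved that all of it is. Their theorem allows arbitrary complex-valued constraints, and it completes work on symmetric constraints in~\cite{CLX10,GW}. But a \#CSP instance may copy a variable at will. The Holant framework drops this assumption. Its variables are the edges of a graph, and its constraints, called signatures, sit at the vertices. In Holant$^c$ problems the only auxiliary signatures are the pins $\Delta_0=[1,0]$ and $\Delta_1=[0,1]$, which fix a variable to a constant. We classify these problems on planar graphs.

\begin{theorem}\label{thm:intro}
Let $\F$ be a finite set of complex-valued Boolean signatures containing $\Delta_0$ and $\Delta_1$. Then $\PlH(\F)$ is \#P-hard unless one of the following holds.
\begin{enumerate}
\item $\F$ is in one of four explicit classes that are tractable on all graphs.
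\item $\F$ is holographically reducible to the FKT algorithm.
\item The weight function of every planar instance is affine, or the weight function of every planar instance is of product type.
\end{enumerate}
In cases 1 and 2 the problem is in $\FP$. In case 3 it is in $\FP^{\NP}$, and it is in $\FP$ if $\F$ is closed under reversing the order of arguments.
\end{theorem}

Theorem~\ref{thm:main} is the formal statement. The next theorem requires no pins, and only cases 1 and 2 arise in it. Let $K=\frac1{\sqrt2}\left[\begin{smallmatrix}1&1\\ \ii&-\ii\end{smallmatrix}\right]$, where $\ii^2=-1$.

\begin{theorem}\label{thm:ternary}
Suppose $\F$ contains a non-degenerate symmetric ternary signature $s$ such that $K^{-1}s$ has none of the forms $[*,*,0,0]$, $[0,0,*,*]$, $[*,0,0,*]$. Then $\PlH(\F)$ is \#P-hard unless $\F$ is transformable to affine, product-type or matchgate signatures, in which case it is in $\FP$.
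\end{theorem}

The choice $s=(=_3)$ is the theorem of Cai and Fu, which our proof uses as a black box. The choice $s=[0,1,0,0]$ classifies planar perfect matchings with arbitrary additional constraints.

Case 3 of Theorem~\ref{thm:intro} quantifies over all planar instances, and one would prefer a condition that can be read off the signatures. No decidable condition can take its place.

\begin{theorem}\label{thm:undec}
Unless $\FP=\#\mathrm P$, no algorithm decides, given a finite set $\F$ of $\{0,\pm1\}$-valued Boolean signatures containing $\Delta_0$, $\Delta_1$ and $(=_4)$, whether $\PlH(\F)\in\FP$.
\end{theorem}

The same conclusion follows for $\PlCSP^2$, the restriction of planar \#CSP in which every variable occurs an even number of times. This small change to the framework of~\cite{CF} therefore rules out a decidable classification.

The closest earlier results are the following.
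(I) Backens~\cite{Bac} classified Holant$^c$ on general graphs, building on~\cite{CHL,CLX18}. The planar classification in~\cite{Bac} needs the two further unary signatures $[1,1]$ and $[1,-1]$, and these eliminate the problems that are tractable only on planar graphs.
(II) Cai, Fu, Guo and Williams~\cite{CFGW} classified planar Holant and $\PlCSP^2$ for symmetric signatures, and showed that matchgates are not universal for planar Holant.
(III) The planar six-vertex and eight-vertex models, each given by one asymmetric signature of arity four, are classified in~\cite{CFS,CFST}.
(IV) Liu, Meng and Wang~\cite{LMW} recently classified all complex-valued Boolean Holant problems on general graphs, with a decidable criterion. By Theorem~\ref{thm:undec}, their decidability result has no planar analogue. Undecidability has also been met in planar graph homomorphisms~\cite{CMY}. There it concerns the existence of certain gadgets, and the domain size is unbounded.

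Our classification leaves one gap. For sets in case 3 that contain a signature with non-affine support, our algorithm uses an NP oracle to find the assignments of nonzero weight. We do not know whether the oracle can be removed. A similar gap for Eulerian orientations~\cite{MWX} was later closed in~\cite{GSS}. The alternatives ``$\FP^{\NP}$'' and ``\#P-hard'' are exclusive unless the polynomial hierarchy collapses.

\section{Preliminaries}

\subsection{Problems and Definitions}

A \emph{signature} of arity $n$ is a function on $\{0,1\}^n$ with algebraic complex values. Its \emph{support} is the set where it is nonzero. A symmetric signature is written $[f_0,\dots,f_n]$, by Hamming weight, and $(=_n)=[1,0,\dots,0,1]$. We treat unary signatures as vectors and binary signatures as matrices. We write $\delta_\rho$ for the indicator of a string $\rho$, and $[x=y]$ for the indicator of a condition. Signature sets are finite unless stated otherwise.

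A \emph{planar grid} $\Omega$ over $\F$ is a plane multigraph with edge set $E$ and a signature $f_v\in\F$ at each vertex $v$. The arguments of $f_v$ are the edges at $v$, in counterclockwise order from a specified one. The \emph{weight function} of $\Omega$ is
\[
w_\Omega(x)=\prod_v f_v(x|_{E(v)}),\qquad x\in\{0,1\}^E .
\]
The problem $\PlH(\F)$ is to compute $\sum_x w_\Omega(x)$, and $\Holant(\F)$ is the same problem on all graphs. The problem $\PlCSP(\F)$ is $\PlH(\F\cup\{=_1,=_2,\dots\})$. It is equivalent to $\PlH(\F\cup\{=_3\})$, because $(=_3)$ generates every equality.

A signature is \emph{realizable} from $\F$ if, up to a nonzero scalar, it is computed by a planar gadget over $\F$ whose dangling edges lie in the outer face in counterclockwise order. For example, we may rotate the arguments of a signature, join two adjacent arguments by a \emph{loop}, or \emph{contract} any argument with a realizable unary signature. We say that $g$ \emph{can be added} to $\F$ if $\PlH(\F\cup\{g\})\le_T\PlH(\F)$. Every realizable signature can be added.

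A nonzero signature of positive arity is \emph{irreducible} if it is not a product of two functions on complementary nonempty sets of variables. These sets need not be intervals. If both pins are present, each irreducible factor of a realizable signature is realizable: pin the other factors to points of their supports.

A signature \emph{has parity} if all strings in its support have Hamming weights of the same parity. A set has parity if each member does, and then so does every signature it realizes. A set is \emph{mirror-closed} if it contains $f(x_n,\dots,x_1)$ whenever it contains $f(x_1,\dots,x_n)$.

Put $u\cdot v=u_0v_0+u_1v_1$. A nonzero vector $u$ is \emph{isotropic} if $u\cdot u=0$. The isotropic vectors are the multiples of the two columns of $K$. We call these columns $k,k'$, in either order, so that $k\cdot k'=1$.

\subsection{Tractable Signature Sets}

Call a multilinear polynomial over $\mathbb Z_4$ \emph{admissible} if it has degree at most two and its cross terms have even coefficients. The class $\sA$ of \emph{affine} signatures consists of the functions $\lambda\,\chi_S\,\ii^{Q}$, where $\chi_S$ is the indicator of an affine subspace $S$ over $\mathbb Z_2$ and $Q$ is admissible. Suppose $f$ has affine support with free variables $y$, and equals $\lambda\,\ii^{Q(y)}$ there, with $\lambda\neq0$ and $Q$ multilinear. Then $f\in\sA$ if and only if $Q$ is admissible~\cite[Section~2]{CF}.

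Let $\mathcal E$ consist of the signatures supported within an antipodal pair $\{\rho,\bar\rho\}$. The class $\sP$ of \emph{product-type} signatures consists of the products of members of $\mathcal E$ on disjoint sets of variables. A binary signature is in $\sP$ if and only if its matrix is singular, diagonal or antidiagonal.

The class $\sM$ of \emph{matchgate} signatures is closed under planar gadgets. Its members have parity, and it contains every signature of arity at most three that has parity. A signature of arity four supported on even weights is in $\sM$ if and only if
\begin{equation}\label{eq:mgi}
f_{0000}f_{1111}-f_{1100}f_{0011}+f_{1010}f_{0101}-f_{1001}f_{0110}=0
\end{equation}
(see~\cite[Section~2]{CF}). Let $\widehat{\sM}=H\sM$, where $H=\frac1{\sqrt2}\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$ and a matrix acts on a signature by acting on every argument. Note that $\Delta_0\notin\widehat\sM$.

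A set $\F$ is \emph{$\mathscr C$-transformable} if some invertible $T$ satisfies $T\tp T\in\mathscr C$ and $T^{-1}\F\subseteq\mathscr C$.

Let $\sT$ consist of the products of unary and binary signatures on disjoint variables. Let $\sW_k$ consist of the signatures that vanish when any two arguments are contracted with $k$. Equivalently, they are the linear combinations of tensor products of $k$ and $k'$ with at most one factor $k'$. Let $\langle\sW_k\rangle$ consist of the products of such signatures on disjoint variables.

The problem $\Holant(\F)$ is in FP if $\F\subseteq\sT$ or $\F\subseteq\langle\sW_k\rangle$~\cite{CLX11}, or if $\F$ is $\sA$- or $\sP$-transformable~\cite{CLX14}. The problem $\PlH(\F)$ is in FP if $\F$ is $\sM$-transformable~\cite{Val}. We need two further classes.

\begin{definition}
A set $\F$ is \emph{planar-affine} if $w_\Omega\in\sA$ for every planar grid $\Omega$ over $\F$. It is \emph{planar-product} if $w_\Omega\in\sP$ for every such $\Omega$.
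\end{definition}

For example, take the pins, $(=_4)$, and the non-affine signature $[x_1=x_3][x_2=x_4]\,\ii^{x_1x_2}$. The equality constraints divide the edges of a grid into classes, and a class that meets no pin is an Eulerian subgraph. Two such classes cross an even number of times, by the Jordan curve theorem. All cross terms in the exponent of $\ii$ are therefore even, and the set is planar-affine. This use of the Jordan curve theorem is due to Cai, Fu and Shao~\cite{CFS}. On general graphs, a related cancellation underlies the local affine signatures of~\cite{CLX18}.

\begin{lemma}\label{lem:alg}
If $\F$ is planar-affine or planar-product, then $\PlH(\F)\in\FP^{\NP}$. The problem is in $\FP$ if every member of $\F$ has affine support, and this holds whenever $\F$ is also mirror-closed.
\end{lemma}
\begin{proof}
The support $S$ of $w_\Omega$ is empty or affine. Using the oracle, repeatedly find a point of $S$ outside the affine hull of the points found so far. This determines $S$ in at most $|E|+2$ rounds. If all signatures have affine support, Gaussian elimination determines $S$ without the oracle.

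Suppose $S\neq\emptyset$, and choose free variables $y_1,\dots,y_m$ among the edges. If $w_\Omega\in\sA$, then $w_\Omega=\lambda\,\ii^{Q(y)}$ on $S$. The values at points $y$ of weight at most two determine $\lambda$ and $Q$, and the sum is computed by the algorithm for $\sA$. If $w_\Omega\in\sP$, then $w_\Omega=\lambda\prod_j r_j^{y_j}$ on $S$. The values at points of weight at most one determine $\lambda$ and the $r_j$, and the sum is $\lambda\prod_j(1+r_j)$.

Finally, joining $f$ to its mirror image by parallel edges gives a planar grid with weight function $f^2$. So every member of a mirror-closed $\F$ has affine support.
\end{proof}

\subsection{Some Known Results}

\begin{theorem}[Cai and Fu~\cite{CF}]\label{thm:CF}
$\PlCSP(\mathcal G)$ is \#P-hard unless $\mathcal G\subseteq\sA$, $\mathcal G\subseteq\sP$ or $\mathcal G\subseteq\widehat\sM$.
\end{theorem}

\begin{theorem}[D\"ur, Vidal and Cirac~\cite{DVC}]\label{thm:DVC}
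Every irreducible ternary signature has one of the forms
\begin{align*}
&a_1\otimes a_2\otimes a_3+b_1\otimes b_2\otimes b_3 &&\text{(type GHZ)},\\
&b_1\otimes a_2\otimes a_3+a_1\otimes b_2\otimes a_3+a_1\otimes a_2\otimes b_3&&\text{(type W)},
\end{align*}
where $a_i,b_i$ are linearly independent for each $i$.
\end{theorem}

A symmetric ternary signature $s$ is determined by its binary cubic form $s(u,u,u)$. If the cubic has three distinct roots, then $s=a^{\otimes3}+b^{\otimes3}$ with $a,b$ independent, and we call $s$ a \emph{symmetric GHZ signature}. If it has exactly two, then $s$ is of type W with $a_1=a_2=a_3$. Otherwise the cubic is a cube, and $s$ is \emph{degenerate}.

\subsection{Some Lemmas}

The first lemma is standard interpolation. Part (b) is a variant of a lemma in~\cite[Section~2]{CF}. For a matrix $B$ and a bit $s$, let
\[
q_s(B)=[x_2=x_1\oplus s]\,[x_3=x_4\oplus s]\,B(x_1,x_4).
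\]

\begin{lemma}\label{lem:interp}
Let $B$ be an invertible $2\times2$ matrix.
(a) If $B$ is realizable, then $B^{-1}$ can be added.
(b) If $q_s(B)$ is realizable, then $q_s(I)$ can be added.
\end{lemma}
\begin{proof}
A chain of $j$ copies realizes $B^j$ or $q_s(B^j)$, respectively. Take a grid with $m$ occurrences of the signature to be added, and let $Z(j)$ be its value when they are all replaced by $B^j$ or $q_s(B^j)$. For $j\in\mathbb Z$, the number $Z(j)$ is a fixed linear function of $(B^{\otimes m})^j$. If $B$ has eigenvalues $\lambda,\mu$, then $\prod_{r=0}^m(X-\lambda^r\mu^{m-r})^{m+1}$ annihilates $B^{\otimes m}$. This gives a linear recurrence for $Z$ with nonzero constant term. Run it backwards from $Z(1),\dots,Z((m+1)^2)$ to obtain $Z(0)$ and $Z(-1)$.
\end{proof}

Given two arguments $i,j$ of a signature $g$, let $N(u)$ be the matrix obtained by contracting each other argument $l$ with a vector $u_l$. Its entries are multilinear in the $u_l$. The entry $N_{ab}$ vanishes identically if and only if no point of the support has $(x_i,x_j)=(a,b)$. The next lemma is due to Popescu and Rohrlich~\cite{PR}; see also~\cite{GG}.

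\begin{lemma}\label{lem:det}
If $g$ is irreducible, then $\det N(u)$ is not identically zero.
\end{lemma}
\begin{proof}
Let $p(z)=\sum_x g(x)\prod_l z_l^{x_l}$. The factors of a multi-affine polynomial involve disjoint variables. So $p$ is irreducible, and it depends on every variable. Write $p=A+Bz_i+Cz_j+Dz_iz_j$, and suppose $AD=BC$. If $A\ne0$, then $pA=(A+Bz_i)(A+Cz_j)$, so $p$ divides a nonzero polynomial that omits $z_i$ or $z_j$. If $A=0$, then $B=0$ or $C=0$, so $z_j$ or $z_i$ divides $p$. Both are impossible. Finally, $AD-BC$ is $\det N(u)$ at $u_l=(1,z_l)$.
\end{proof}

We also use the following \emph{identity test}. Suppose a polynomial is homogeneous of degree at most $d$ in each $u_l\in\mathbb C^2$, and $U$ is a set of $d+1$ pairwise independent vectors. If the polynomial vanishes whenever all $u_l\in U$, then it is zero. This follows one variable at a time.

\subsection{Outline of the Proof}

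If $\F$ realizes an irreducible ternary signature, then apart from one tractable exception we find a basis in which the problem is a planar \#CSP (Section~\ref{sec:ternary}). If it does not, then either $\F\subseteq\sT$, or $\F\subseteq\sM$, or $(=_4)$ can be added (Section~\ref{sec:noternary}).

The central case is thus the one with $(=_4)$, treated in Section~\ref{sec:eq4}. Pairs of parallel edges now simulate a planar \#CSP. The difficulty is that two variables can be exposed together only when they lie on a common face, so an obstruction to tractability might stay hidden. We avoid this by working with the weight function of a whole closed grid. We show that a minimal obstruction is always visible on two consecutive edges at some vertex.

\section{When $\F$ Realizes an Irreducible Ternary Signature}\label{sec:ternary}

The passage from a ternary signature to \#CSP follows the plan of Cai, Huang and Lu~\cite{CHL}. The use of the triangle gadget with Theorem~\ref{thm:DVC} is due to Backens~\cite{Bac}. We prove the versions needed here, which use fewer unary signatures.

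\begin{lemma}\label{lem:ghz}
Suppose $\F$ realizes a symmetric GHZ signature $s=a^{\otimes3}+b^{\otimes3}$. Suppose also that $a,b$ are not both isotropic, or that $\F$ realizes a nonzero non-isotropic unary signature. Then $\PlH(\F)$ is \#P-hard unless $\F$ is $\sA$-, $\sP$- or $\sM$-transformable.
\end{lemma}
\begin{proof}
We first realize a unary $u$ with $u\cdot a\neq0$ and $u\cdot b\ne0$. If $a,b$ are both isotropic, any nonzero non-isotropic $u$ will do. Otherwise put $\alpha=a\cdot a$, $\beta=b\cdot b$ and $\gamma=a\cdot b$, so that $\alpha\beta\neq\gamma^2$. A loop on $s$ gives $r=\alpha a+\beta b\ne0$. If $r$ is orthogonal to neither $a$ nor $b$, take $u=r$. If not, say $r\cdot b=\alpha\gamma+\beta^2=0$. Then $r\cdot a\ne0$, so contracting two arguments of $s$ with $r$ realizes $a$. If $\alpha\gamma=0$ then $\beta=0$, which contradicts either $r\ne0$ or $\alpha\beta\ne\gamma^2$. So $u=a$ will do.

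Let $T$ have columns $a/(u\cdot a)$ and $b/(u\cdot b)$. Up to a scalar, $s=T[1,0,0,\lambda]$ with $\lambda\ne0$. Contracting $s$ with $u$ gives $D=T\operatorname{diag}(1,\lambda)T\tp$. Add $D^{-1}$ by Lemma~\ref{lem:interp}. Joining two copies of $s$ along two edges, each carrying $D^{-1}$, gives $J=TT\tp$. Add $J^{-1}$.

Joining an argument of $g$ to an argument of $g'$ through $J^{-1}$ amounts to joining $T^{-1}g$ and $T^{-1}g'$ by a plain edge. We can therefore simulate every planar grid over the signatures $T^{-1}g$ with $g$ realizable. These include $T^{-1}\F$ and $[1,0,0,\lambda]$. They include $[1,0,\lambda^{-1}]$, from $g=JD^{-1}J$, and the matrix $T\tp T$, from $g=JJ$. Attaching $[1,0,\lambda^{-1}]$ to $[1,0,0,\lambda]$ gives $(=_3)$. Hence
\[
\PlCSP(\{T\tp T\}\cup T^{-1}\F)\le_T\PlH(\F).
\]
By Theorem~\ref{thm:CF}, the problem is \#P-hard unless $\{T\tp T\}\cup T^{-1}\F$ is contained in $\sA$, $\sP$ or $\widehat\sM$. In the last case, $TH$ witnesses that $\F$ is $\sM$-transformable.
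\end{proof}

\begin{lemma}\label{lem:triangle}
Let $f$ be an irreducible ternary signature.
\begin{enumerate}
\item[(a)] If $f$ has type W and $a_i\cdot a_j\ne0$ for some $i\neq j$, then $f$ realizes a symmetric GHZ signature $s$, and a unary signature whose linear form divides the cubic form of $s$.
\item[(b)] In all cases, $f$ realizes a symmetric GHZ signature or an irreducible ternary signature in some $\sW_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_u$ be the matrix obtained by contracting the first argument with $u$. Put $t=\operatorname{tr}M_u$ and $d=\det M_u$. The linear form $t$ is realized by a loop on the last two arguments. Join three copies of $f$ in a triangle, leaving their first arguments dangling. The result $s$ is invariant under cyclic shifts of its three bits, so it is symmetric. Its cubic form is
\[
\operatorname{tr}M_u^3=t(t^2-3d).
\]
The same construction applies to each rotation of $f$.

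For type W, the form $d$ is a nonzero multiple of $(u\cdot a_1)^2$, and $t$ is $(a_2\cdot a_3)(u\cdot b_1)$ plus a multiple of $u\cdot a_1$. If $a_2\cdot a_3\ne0$, the cubic has three distinct roots. By rotation this proves (a). Three pairwise orthogonal nonzero vectors in $\mathbb C^2$ are multiples of one isotropic vector $k$. So if (a) does not apply, then $f\in\sW_k$. This proves (b) for type W.

For type GHZ, the form $d$ is a nonzero multiple of $(u\cdot a_1)(u\cdot b_1)$, and
\[
t=(a_2\cdot a_3)(u\cdot a_1)+(b_2\cdot b_3)(u\cdot b_1).
\]
If $t\neq0$ for some rotation, the cubic is not a cube, because $d$ is not a multiple of $t^2$. Then $s$ is a symmetric GHZ signature or has type W, and we are done. If $t=0$ for all rotations, the $a_i$ are multiples of one isotropic vector, and so are the $b_i$. Then $f$ itself is a symmetric GHZ signature.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ternary}]
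The excluded forms say that $s\in\sW_k$ for some $k$, or that $s=a^{\otimes3}+b^{\otimes3}$ with $a,b$ both isotropic. So if $s$ is a symmetric GHZ signature, Lemma~\ref{lem:ghz} applies. Otherwise $s$ has type W with $a_1=a_2=a_3$ non-isotropic. Lemma~\ref{lem:triangle}(a) gives some $a^{\otimes3}+b^{\otimes3}$ and a unary $t$ dividing its cubic form. Such a $t$ is a multiple of neither $a$ nor $b$. If $a,b$ are both isotropic, then $t$ is not, and Lemma~\ref{lem:ghz} again applies.
\end{proof}

The matrix $T$ in this proof depends only on $s$. The theorem therefore also holds for infinite $\F$, with the conventions of~\cite{CF}. For $s=(=_3)$ the proof gives $T=I$.

\begin{theorem}\label{thm:with-ternary}
Suppose $\F$ contains both pins and realizes an irreducible ternary signature. Then $\PlH(\F)$ is \#P-hard unless $\F$ is $\sA$-, $\sP$- or $\sM$-transformable, or $\F\subseteq\langle\sW_k\rangle$ for some $k$.
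\end{theorem}
\begin{proof}
By Lemma~\ref{lem:ghz} we may assume that no symmetric GHZ signature is realizable. Lemma~\ref{lem:triangle}(b) then gives an irreducible
\[
f=c_0\,k\otimes k\otimes k+c_1\,k'\otimes k\otimes k+c_2\,k\otimes k'\otimes k+c_3\,k\otimes k\otimes k',\qquad c_1c_2c_3\ne0 .
\]
Let $Z$ be the set of $z$ such that $zk+k'$ is realizable. The pins give two elements of $Z$. Contracting the last two arguments of $f$ shows that $(c_0+c_2y+c_3z)/c_1\in Z$ for all $y,z\in Z$. If $Z$ were finite, these numbers would take at least $2|Z|-1>|Z|$ values. So $Z$ is infinite.

Attaching an invertible realizable matrix $N$ to the first argument of $f$ gives a signature of type W with $a_1=Nk$ and $a_2=a_3=k$. By Lemma~\ref{lem:triangle}(a), we must have $k\tp Nk=0$.

Now let $g$ be an irreducible factor of a member of $\F$, and take any two of its arguments. The polynomial $\det N(u)\cdot k\tp N(u)k$ vanishes whenever all $u_l$ are realizable. By the identity test and Lemma~\ref{lem:det}, $k\tp N(u)k$ is identically zero. Thus $g\in\sW_k$.
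\end{proof}

\section{A Dichotomy When $\F$ Contains $(=_4)$}\label{sec:eq4}

Throughout this section $\F$ contains $\Delta_0$, $\Delta_1$ and $(=_4)$, and so it realizes every equality of even arity. Grids may use any realizable signatures, including constants. To \emph{pin an edge}, delete it and pin the two arguments that it joined. This gives another planar grid, whose weight function is the corresponding restriction of $w_\Omega$.

The \emph{double} of a signature $g$ of arity $n$ is
\[
g^{(2)}(x_1,x_1',\dots,x_n,x_n')=g(x_1,\dots,x_n)\prod_j[x_j=x_j'].
\]
Let $\D$ be the set of all $g$ whose double is realizable. It contains $\Delta_0$, $\Delta_1$ and $[1,1]$. It is closed under pinning a variable, summing over a variable, and multiplying unary members pointwise. Doubling every edge of a planar \#CSP instance shows that
\begin{equation}\label{eq:double}
\PlCSP(\D')\le_T\PlH(\F)\quad\text{for every finite }\D'\subseteq\D .
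\end{equation}

Call two distinct edges \emph{neighbours} if they are consecutive around some vertex. If $w_\Omega$ is irreducible, then all edges of $\Omega$ lie in one component. Any two edges are then linked by a sequence of neighbours.

\begin{lemma}\label{lem:tap}
Let $e,e'$ be neighbours in a planar grid $\Omega$. Contract every other variable $l$ of $w_\Omega$ with a unary $u_l\in\D$. The resulting binary function $N(u)$ of $(x_e,x_{e'})$ is in $\D$. The same holds for the unary function obtained by retaining a single edge.
\end{lemma}
\begin{proof}
Insert the binary signature $u_l^{(2)}$ into each edge $l$. The edges $e,e'$ border a common face. Subdivide each by a vertex $(=_4)$ whose two spare edges point into that face, and make that face the outer face. A single edge is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:product}
If $\D\subseteq\sP$ and $\D\not\subseteq\sA$, then $\F$ is planar-product.
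\end{lemma}
\begin{proof}
A non-affine member of $\D$ has a non-affine factor in $\mathcal E$. Pin the other factors, and sum over all but one variable of this factor. We get $[1,\lambda]\in\D$ with $\lambda^4\ne0,1$. Hence
\[
U=\{\Delta_0,\ \Delta_1,\ [1,1],\ [1,\lambda],\ [1,\lambda^2]\}
\]
consists of five pairwise independent members of $\D$.

Suppose $w_\Omega\notin\sP$. Then it has an irreducible factor outside $\mathcal E$. After pinning the edges of the other factors, we may assume that $w_\Omega$ is itself irreducible and outside $\mathcal E$.

Let $e,e'$ be neighbours. By Lemma~\ref{lem:tap}, $N(u)$ is singular, diagonal or antidiagonal whenever all $u_l\in U$. So for all bits $a,b$, the polynomial $\det N\cdot N_{aa}\cdot N_{b\bar b}$ vanishes at these points. It has degree four in each $u_l$, so it is zero. By Lemma~\ref{lem:det}, either both diagonal entries of $N$ vanish identically or both off-diagonal entries do. Thus $x_e\oplus x_{e'}$ is constant on the support of $w_\Omega$. As this holds for all neighbours, $w_\Omega\in\mathcal E$, a contradiction.
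\end{proof}

\begin{lemma}\label{lem:affine}
If $\D\subseteq\sA$, then $\F$ is planar-affine.
\end{lemma}
\begin{proof}
Suppose not, and choose $\Omega$ with the fewest edges such that $w=w_\Omega\notin\sA$. Let $S$ be the support of $w$. Pinning any edge gives an affine function. Since $\sA$ is closed under products, $w$ is irreducible, and no variable is constant on $S$. We shall find a non-affine member of $\D$.

\medskip\noindent\emph{Step 1: $S$ is affine.}
By minimality,
\begin{center}
$(*)$\quad if three points of $S$ agree on some edge, then their sum is in $S$.
\end{center}
Suppose $p,q,r\in S$ and $p\oplus q\oplus r\notin S$. These points are distinct, and there is no edge on which all three agree. Rename the two values of each variable so that the majority value among $p,q,r$ is $0$. Then $p,q,r$ are the indicator vectors of a partition of $E$ into three parts, at most one of them empty. Their sum $\mathbf 1$ is not in $S$.

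Let $v\in S$ vanish on an edge in the part of $p$. By $(*)$, $v'=v\oplus q\oplus r\in S$. Since $p\oplus v\oplus v'=\mathbf 1$, the points $p,v,v'$ agree on no edge. On the part of $p$ we have $v=v'$ and $p=1$, so $v$ vanishes on that whole part. By symmetry, every point of $S$ is constant on each part.

If a part is empty, it follows that $S=\{p,q,r\}$. Otherwise view $S$ as a subset of $\{0,1\}^3$ containing $100,010,001$ but not $111$. By $(*)$, a point of weight two in $S$ would give $000\in S$. Again by $(*)$, this would give $110,101\in S$, and then $111=100\oplus110\oplus101\in S$. So $S=\{p,q,r\}$ here too.

Some neighbours $e,e'$ lie in different parts. The pair $(x_e,x_{e'})$ takes three different values on $S$. With all $u_l=[1,1]$, Lemma~\ref{lem:tap} gives a member of $\D$ with exactly three nonzero entries, which is not affine. Hence $S$ is affine.

\medskip\noindent\emph{Step 2: ratios of nonzero values.}
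Let $\Lambda=\{\lambda\neq0:[1,\lambda]\in\D\}$. It contains $1$, is closed under multiplication, and consists of fourth roots of unity. So it is a group. We claim that $w(\sigma)/w(\tau)\in\Lambda$ for all distinct $\sigma,\tau\in S$. If the smallest subcube containing $\sigma,\tau$ contains a third point of $S$, use induction on the Hamming distance. Otherwise retain one edge where they differ, put pins on the edges where they agree, and put $[1,1]$ on the rest. Lemma~\ref{lem:tap} gives a unary member of $\D$ with entries $w(\sigma)$ and $w(\tau)$. This proves the claim.

\medskip\noindent\emph{Step 3: the phases.}
Let $m=\dim S$. By Step 2 and $w\notin\sA$, we have $m\ge2$. So some neighbours $e,e'$ are neither equal throughout $S$ nor opposite throughout $S$. Extend $y_1=x_e$, $y_2=x_{e'}$ to a set of free variables $y_1,\dots,y_m$. On $S$, the function $w$ is a constant times $\ii^{Q(y)}$, where $Q$ is multilinear and not admissible.

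If $m=2$, Lemma~\ref{lem:tap} with all $u_l=[1,1]$ puts the non-affine function $\ii^{Q}$ in $\D$. So let $m\geq3$. Each substitution $y_j=0$ leaves an admissible polynomial. Hence $Q=Q_0+c\,y_1\cdots y_m$ with $Q_0$ admissible and $c\neq0$. The substitution $y_1=1$ also leaves an admissible polynomial, which forces $m=3$ and $c=2$. Therefore
\[
R(y_1,y_2)=\frac{w(y_1,y_2,1)}{w(y_1,y_2,0)}=\ii^{a}(-1)^{y_1y_2+\ell(y_1,y_2)}
\]
for some constant $a$ and linear form $\ell$. This ratio takes some value $\lambda$ three times and $-\lambda$ once. By Step 2, $[1,\lambda^{-1}]\in\D$. Put this unary on the edge $y_3$, and put $[1,1]$ on the remaining edges other than $e,e'$. Lemma~\ref{lem:tap} shows that
\[
w(y_1,y_2,0)\bigl(1+R(y_1,y_2)/\lambda\bigr)\in\D .
\]
This function has exactly three nonzero entries, a contradiction.
\end{proof}

\begin{theorem}\label{thm:eq4}
If $\F$ contains $\Delta_0$, $\Delta_1$ and $(=_4)$, then $\PlH(\F)$ is \#P-hard unless $\F$ is planar-affine or planar-product.
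\end{theorem}
\begin{proof}
If $\F$ is neither, then $\D\not\subseteq\sA$ by Lemma~\ref{lem:affine}, and so $\D\not\subseteq\sP$ by Lemma~\ref{lem:product}. Also $\Delta_0\in\D\setminus\widehat\sM$. Apply Theorem~\ref{thm:CF} and~\eqref{eq:double} to $\Delta_0$ and one witness for each of the two non-inclusions.
\end{proof}

\section{When $\F$ Realizes No Irreducible Ternary Signature}\label{sec:noternary}

\subsection{Arity Reduction}

Put $\sT^+=\sT$. Let $\sT^-$ consist of the signatures
\[
\prod_B f_B(x_B)\prod_{\{B,B'\}\text{ crossing}}(-1)^{x_{\min B}\,x_{\min B'}} ,
\]
where the blocks $B$ partition the arguments into singletons and pairs, and each $f_B$ has parity. Pairs $\{i<j\}$ and $\{i'<j'\}$ \emph{cross} if $i<i'<j<j'$ or $i'<i<j'<j$.

We have $\sT^-\subseteq\sM$. Indeed, draw each pair as a chord of a disc, and place $f_B$ next to the endpoint $\max B$. At each crossing place $[x_1=x_3][x_2=x_4](-1)^{x_1x_2}$, which satisfies~\eqref{eq:mgi}.

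Both $\sT^+$ and $\sT^-$ are closed under pinning and under complementing a variable, since any sign that arises can be absorbed into the factors $f_B$. The class $\sT^+$ is also closed under contraction with any vector.

Let $g(\mathbf 0)=1$, and let $e_i$ denote the $i$th unit string. Call $\{i,j\}$ \emph{linked} if $g(e_i+e_j)\ne g(e_i)g(e_j)$. Suppose $g\in\sT^\epsilon$. A pair with a reducible factor $f_B$ can be split into singletons. (For $\epsilon=-$, such a factor is a multiple of $\Delta_0\otimes\Delta_0$, so no sign changes on the support.) After splitting, the pairs are exactly the linked pairs, and $f_B$ is obtained from $g$ by setting the other variables to $0$. Consequently:
\begin{center}
$(\dagger)$\quad a member of $\sT^\epsilon$ that is nonzero at $\mathbf 0$ is determined by its entries of weight at most two.
\end{center}
The next proof compares a signature with the model determined by these entries. Cai and Fu use the same device for matchgates~\cite[Section~5]{CF}.

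\begin{lemma}\label{lem:reduce}
Suppose $\F$ contains both pins, realizes no irreducible ternary signature, and $\F\not\subseteq\sT^\epsilon$. If $\epsilon=-$, assume also that $\F$ has parity. Then $\F$ has parity and realizes one of the following, where $s,t$ are bits.
\begin{enumerate}
\item[$(\alpha)$] A signature of even arity at least four whose support is an antipodal pair.
\item[$(\beta)$] $[x_2=x_1\oplus s]\,[x_3=x_4\oplus t]\,h(x_1,x_4)$, with $\det h\ne0$.
\item[$(\gamma_\epsilon)$] $[x_3=x_1\oplus s]\,[x_4=x_2\oplus t]\,h(x_1,x_2)$, with $h_{00}h_{11}\ne\epsilon\, h_{01}h_{10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\notin\sT^\epsilon$ be realizable and of least arity $n$. The hypotheses give $n\ge4$. Fix $\sigma$ in its support, and put $\tilde f(x)=f(x\oplus\sigma)/f(\sigma)$. Every proper pinning of $\tilde f$ is in $\sT^\epsilon$. In particular, pinning all but three variables to $0$ shows that the linked pairs of $\tilde f$ are disjoint. So some $g\in\sT^\epsilon$ agrees with $\tilde f$ on all strings of weight at most two. By $(\dagger)$, $\tilde f$ and $g$ agree after any one variable is pinned to $0$. Hence
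\begin{equation}\label{eq:top}
\tilde f=g+c\,\delta_{\mathbf 1},\qquad c\neq0 .
\end{equation}
Also by $(\dagger)$,
\begin{center}
$(\ddagger)$\quad if $g'\in\sT^\epsilon$ has arity at least three, $g'(\mathbf 0)\neq0$ and $c'\ne0$, then $g'+c'\delta_{\mathbf 1}\notin\sT^\epsilon$.
\end{center}

Suppose that some member of $\F$ lacks parity, so that $\epsilon=+$. Choose two points of its support with opposite parities at minimum distance, and pin the variables on which they agree. The result has odd arity, and its support is an antipodal pair. A cyclic string of odd length at least three has two adjacent equal bits, and a loop there preserves both points. Repeating this realizes a unary signature with two nonzero entries. Together with the pins, we have three pairwise independent unary signatures.

Express these three vectors in the coordinates of the first variable of $\tilde f$. Two of them have $u_1\ne0$, and at least one of those two has $u_0+u_1g(e_1)\ne0$. Contract~\eqref{eq:top} with that vector. By $(\ddagger)$, the result is outside $\sT^+$. It has arity $n-1$, contrary to the choice of $f$. Thus $\F$ has parity.

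Now $\tilde f$ and $g$ are supported on even weights, so $n$ is even. If there is no linked pair, then $g=\delta_{\mathbf 0}$ and $f$ has form $(\alpha)$. Otherwise pin both variables of a linked pair $\{i,j\}$ to $1$ in~\eqref{eq:top}. By $(\ddagger)$ and minimality, $n=4$. Let $i',j'$ be the other two arguments. Then $\tilde f$ is supported on $x_i=x_j$, $x_{i'}=x_{j'}$. As a function of $(x_i,x_{i'})$, its matrix is
\[
\begin{bmatrix}1&\mu\\ \lambda&\epsilon'\lambda\mu+c\end{bmatrix},
\]
where $\epsilon'=\epsilon$ if the two pairs cross and $\epsilon'=+$ otherwise. The inequality $h_{00}h_{11}\neq\epsilon'h_{01}h_{10}$ is preserved by transposing and by exchanging rows or columns. So $f$ has form $(\gamma_\epsilon)$ if the pairs cross, and a rotation of $f$ has form $(\beta)$ if they do not.
\end{proof}

\subsection{Obtaining $(=_4)$}

\begin{theorem}\label{thm:get4}
Suppose $\F$ contains both pins and realizes no irreducible ternary signature. If $\F\not\subseteq\sT$ and $\F\not\subseteq\sM$, then $(=_4)$ can be added to $\F$.
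\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:reduce} with $\epsilon=+$. This shows that $\F$ has parity, so we can also apply it with $\epsilon=-$. We obtain $(\alpha)$, or $(\beta)$, or both $(\gamma_+)$ and $(\gamma_-)$. To \emph{join} two signatures of arity four will mean to connect arguments $3,4$ of the first to arguments $4,3$ of the second. This is a planar gadget.

\medskip\noindent\emph{Form $(\beta)$.}
If $s=t=0$, Lemma~\ref{lem:interp}(b) gives $q_0(I)=(=_4)$. If $s=t=1$, it gives $\delta_{0110}+\delta_{1001}$. A rotation of this signature has form $(\beta)$ with $s=t=0$. If $s\ne t$, rotate so that $s=0$, and join two copies. The result is $q_0\bigl(h\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]h\tp\bigr)$, which is again the first case.

\medskip\noindent\emph{Form $(\alpha)$.}
Let the support be $\{\rho,\bar\rho\}$. If the arity $n$ is four, the signature has form $(\beta)$. Let $n\geq6$. If $\rho$ has two adjacent equal bits, a loop gives form $(\alpha)$ with arity $n-2$. Otherwise $\rho$ alternates. Connect $n-2$ consecutive arguments of two copies in a planar way. Each support point of either copy matches exactly one of the other, so we get form $(\alpha)$ with arity four.

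\medskip\noindent\emph{Forms $(\gamma_\pm)$.}
For a signature of either form, put $P=h_{00}h_{11}$ and $Q=h_{01}h_{10}$. Join it to a second one with data $s',t',h',P',Q'$. The remaining arguments are $x_1,x_2,y_1,y_2$ in cyclic order. They satisfy $y_1=x_2\oplus t\oplus s'$ and $y_2=x_1\oplus s\oplus t'$, and the value is $h(x_1,x_2)h'(y_1,y_2)$. After rotation this has the shape in $(\beta)$. Up to sign, its determinant is
\[
PP'-QQ'\ \text{ if } t\oplus s'=s\oplus t',\qquad PQ'-QP'\ \text{ otherwise}.
\]
For two copies of the same signature, the determinant is $\pm(P^2-Q^2)$. So we are done unless $P^2=Q^2$ for both signatures. In that event $(\gamma_+)$ has $P=-Q\ne0$, and $(\gamma_-)$ has $P'=Q'\ne0$. Joining the two gives determinant $\pm2PP'\ne0$.
\end{proof}

\section{Main Theorem}

\begin{theorem}\label{thm:main}
Let $\F$ be a finite set of complex-valued Boolean signatures containing $\Delta_0$ and $\Delta_1$. Then $\PlH(\F)$ is \#P-hard unless one of the following holds.
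\begin{enumerate}
\item $\F\subseteq\sT$, or $\F\subseteq\langle\sW_k\rangle$ for some $k$, or $\F$ is $\sA$-transformable, or $\F$ is $\sP$-transformable. Then $\Holant(\F)\in\FP$.
\item $\F$ is $\sM$-transformable. Then $\PlH(\F)\in\FP$.
\item $\F$ is planar-affine or planar-product. Then $\PlH(\F)\in\FP^{\NP}$. The problem is in $\FP$ if $\F$ is mirror-closed or all its members have affine support.
\end{enumerate}
\end{theorem}
\begin{proof}
The algorithms are in Section~2.2. Suppose none of the conditions holds. If $\F$ realizes an irreducible ternary signature, apply Theorem~\ref{thm:with-ternary}. Otherwise add $(=_4)$ by Theorem~\ref{thm:get4}. The enlarged set is still neither planar-affine nor planar-product, so Theorem~\ref{thm:eq4} applies.
\end{proof}

\begin{corollary}
Case 3 can be omitted from Theorem~\ref{thm:main} if $\F$ realizes an irreducible ternary signature, or does not have parity, or is mirror-closed and nonnegative.
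\end{corollary}
\begin{proof}
The first claim is Theorem~\ref{thm:with-ternary}, and the second then follows from Lemma~\ref{lem:reduce}. For the third, the two-vertex grid in Lemma~\ref{lem:alg} shows that in case 3 the squares $f^2$, $f\in\F$, all lie in $\sA$ or all lie in $\sP$. Taking nonnegative square roots gives $\F\subseteq\sA$ or $\F\subseteq\sP$.
\end{proof}

\section{The Criterion Is Undecidable}

Fix a finitely presented torsion-free group $G_0=\langle g_1,\dots,g_{n-1}\mid R_0\rangle$ with unsolvable word problem. Collins and Miller~\cite{CM} construct one of cohomological dimension two, which is therefore torsion-free. We may assume that no generator is trivial. Let $g_n$ be a further symbol, and write $[x,y]=xyx^{-1}y^{-1}$.

We encode words in these generators as signatures. Planar grids will then act as pictures over a group presentation. Detecting a central involution by such pictures is an idea used by Slofstra~\cite{Slo} for nonlocal games. The wreath product below is modelled on the embedding theorem of Neumann and Neumann~\cite{NN}.

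\subsection{A Group Embedding}

We use strings over the letters $a,b,c$. The inverse of a string means its reversal, and no cancellation is performed. Define
\[
\tau=(ab)^4,\qquad c_j=\tau^{-2^j}c\,\tau^{2^j},\qquad
h_i=\bigl[[c_{4i-3},c_{4i-2}],[c_{4i-1},c_{4i}]\bigr]\quad(1\le i\le n).
\]
For a word $v$ in $g_1,\dots,g_n$, let $v(h)$ be the string obtained by substituting $h_i$ for $g_i$. Let $R$ consist of the strings $v(h)$, $v\in R_0$, and their reversals. Given a word $\omega$ in the generators of $G_0$, let $s=[g_n,\omega](h)$. Each of the three letters occurs in $s$ a positive even number of times.

\begin{lemma}\label{lem:group}
Suppose $\omega\ne1$ in $G_0$. There is a group $\Gamma$ with involutions $a,b,c$ and a central involution $z\neq1$ such that, for every substitution $\theta:\{a,b,c\}\to\{a,b,c,1\}$, the following hold in $\Gamma$:
\[
\theta(r)=1\ \ (r\in R),\qquad
\theta(s)=\begin{cases}z&\text{if $\theta$ is the identity},\\1&\text{otherwise}.\end{cases}
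\]
\end{lemma}
\begin{proof}
We use the fact that groups embed in their HNN extensions and amalgamated products~\cite[Chapter~IV]{LS}. Start with $G_0\times\langle z\rangle$, where $z$ has order two. Since $\omega$ has infinite order, $\omega\mapsto\omega z$, $z\mapsto z$ defines an automorphism of $\langle\omega\rangle\times\langle z\rangle$. Form the corresponding HNN extension, with stable letter $g_n$. In it $z$ is central, $[g_n,\omega]=z$, and every $g_i$ has infinite order.

For $i=1,\dots,n$ in turn, let $V_i$ be the free product of four groups of order two, generated by $u_{4i-3},\dots,u_{4i}$. Amalgamate the current group with $V_i\times\langle z\rangle$ along $\mathbb Z\times\mathbb Z_2$, identifying $z$ with $z$ and
\[
g_i\quad\text{with}\quad\bigl[[u_{4i-3},u_{4i-2}],[u_{4i-1},u_{4i}]\bigr].
\]
Call the final group $G$. The element $z$ is still nontrivial and central.

Let $D=\langle a,b\mid a^2,b^2\rangle$ be the infinite dihedral group. Consider the wreath product $\bigl(\bigoplus_{D}G\bigr)\rtimes D$, where conjugation by $d\in D$ moves position $p$ to $dp$. Let $c$ be the tuple with entry $u_l$ at position $\tau^{2^l}$ for $1\le l\le4n$, and with trivial entries elsewhere. Then $c^2=1$. We compute $\theta(h_i)$ in four cases. We use the fact that $2^l+2^j$ determines the multiset $\{l,j\}$.

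\begin{enumerate}
\item \emph{$\theta$ is the identity.} The tuple $c_j$ has entry $u_l$ at $\tau^{2^l-2^j}$. For $j\ne j'$, the supports of $c_j$ and $c_{j'}$ meet only at position $1$, where the entries are $u_j$ and $u_{j'}$. So $h_i$ has entry $g_i$ at position $1$ and is trivial elsewhere.
\item \emph{$\theta$ exchanges $a,b$ and fixes $c$.} Then $\theta(\tau)=\tau^{-1}$, and $\theta(c_j)$ is supported on the positions $\tau^{2^l+2^j}$. For $j\ne j'$, the commutator $\theta([c_j,c_{j'}])$ is trivial outside $\tau^{2^j+2^{j'}}$. The two inner commutators of $\theta(h_i)$ thus have disjoint supports, and $\theta(h_i)=1$.
\item \emph{$\{\theta(a),\theta(b)\}=\{a,b\}$ and $\theta(c)\ne c$.} Then $\theta(h_i)$ lies in the second derived subgroup of $D$, which is trivial.
\item \emph{$\{\theta(a),\theta(b)\}\ne\{a,b\}$.} Then $\theta(ab)\in\{1,a,b,c,ac,ca,bc,cb\}$. The tuple $c$ is supported on rotations of $D$, and $aca$ is supported on reflections. So they commute, and $(ac)^4=1$. Likewise $(bc)^4=1$. Hence $\theta(\tau)=1$, all the $\theta(c_j)$ coincide, and $\theta(h_i)=1$.
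\end{enumerate}

The tuples with entries in $\{1,z\}$ and an even number of entries $z$ form a normal subgroup. Let $\Gamma$ be the quotient by it. The copies of $z$ at all positions become one nontrivial central element. The relations $R_0$ and $[g_n,\omega]=z$ hold in $G$, so the four cases give the result.
\end{proof}

\subsection{From Words to Signatures}

For a string $r$, let $f_r$ be the 0-1 signature of arity $|r|$ which requires arguments carrying the same letter to be equal. Let $y_a,y_b,y_c$ denote the three common values. For $r=s^{\pm1}$, put $f_r^*=f_r\cdot(-1)^{y_ay_by_c}$, and call vertices with these signatures \emph{marked}. Put $\eta=[x_1=x_2][x_3=x_4](-1)^{x_1x_3}$, and
\[
\F_\omega=\{\Delta_0,\ \Delta_1,\ (=_4),\ \eta,\ f_s^*,\ f^*_{s^{-1}}\}\cup\{f_r:r\in R\}.
\]
This finite set is computable from $\omega$. It is mirror-closed and $\{0,\pm1\}$-valued. Two loops on $\eta$ give the weight function $(-1)^{xy}$, so $\F_\omega$ is never planar-product.

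\begin{lemma}\label{lem:word}
$\F_\omega$ is planar-affine if and only if $\omega\ne1$ in $G_0$.
\end{lemma}
\begin{proof}
In a grid over $\F_\omega$, the equalities imposed at the vertices divide the edges into classes. Call a class \emph{free} if it meets no pin. If $w_\Omega\neq0$, its support is an affine space with one free variable $y_A$ for each free class $A$. There $w_\Omega=(-1)^{p}$ for a multilinear polynomial $p$ over $\mathbb Z_2$ of degree at most three. The coefficient of $y_Ay_By_C$ is the parity of the number of marked vertices whose letters lie in $A,B,C$, in some order. The function $w_\Omega$ is affine exactly when all these coefficients vanish.

Suppose $\omega=1$. Then $s^{-1}$ is trivial in $\langle a,b,c\mid a^2,b^2,c^2,R\rangle$. So $s^{-1}$ can be obtained from the empty string by inserting and deleting squares of letters and members of $R$. Follow these steps with a planar gadget whose edges carry letters and whose dangling edges spell the current string. To insert a square, add a wire. To insert $r\in R$, add a vertex $f_r$. To delete a square, connect two adjacent dangling edges, discarding any closed curve without vertices. To delete $r$, insert $r^{-1}$ next to it and cancel. Finally, attach one vertex $f_s^*$ to the gadget spelling $s^{-1}$. The resulting grid has no pins, and all edges of a class carry the same letter. Its only marked vertex therefore meets three distinct free classes, and $w_\Omega\notin\sA$.

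Now suppose $\omega\ne1$. Take any planar grid and an ordered triple $(A,B,C)$ of distinct free classes. Label their edges by $a,b,c\in\Gamma$ respectively, and label all other edges by $1$. The \emph{value} of a vertex is the product of its labels in counterclockwise order. At a pin, at $(=_4)$ and at $\eta$, the value is $1$. At any other vertex it is $\theta(r)$ or $\theta(s)^{\pm1}$ for some substitution $\theta$. By Lemma~\ref{lem:group}, the value is $z$ at each marked vertex whose letters $a,b,c$ lie in $A,B,C$ respectively, and it is $1$ elsewhere.

The product of all the values is $1$. To see this, note that the values are central, so they do not depend on the starting edge. Contracting a non-loop edge with label $e$ merges cyclic words $Ue$ and $eV$ into $UV=(Ue)(eV)$, so it multiplies the two values. After contracting a spanning tree, each component is one vertex with noncrossing loops, and its word cancels completely.

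Since $z\ne1$, the number of vertices with value $z$ is even. Summing over the six orderings of $A,B,C$ shows that the coefficient of $y_Ay_By_C$ is zero. Hence $w_\Omega\in\sA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
If $\omega=1$, then $\PlH(\F_\omega)$ is \#P-hard by Lemma~\ref{lem:word} and Theorem~\ref{thm:eq4}. If $\omega\ne1$, it is in FP by Lemmas~\ref{lem:word} and~\ref{lem:alg}. Unless $\FP=\#\mathrm P$, deciding tractability would solve the word problem of $G_0$.
\end{proof}

Lemma~\ref{lem:word} shows, with no complexity assumption, that being planar-affine is undecidable. Since $\F_\omega$ realizes all even equalities, $\PlH(\F_\omega)$ is equivalent to $\PlCSP^2(\F_\omega)$. This gives the claim about $\PlCSP^2$ in the introduction.

The tractable sets $\F_\omega$ lie outside the reach of matchgates. If $T^{-1}$ maps both pins into $\sM$, then $T$ is diagonal or antidiagonal, and $T^{-1}(=_4)$ violates~\eqref{eq:mgi}. So $\F_\omega$ is not $\sM$-transformable. Their tractability also depends on planarity. With the crossover $[x_1=x_3][x_2=x_4]$ adjoined, we can close $f_s^*$ by pairing arguments that carry equal letters, and this gives a non-affine weight function. By Theorem~\ref{thm:eq4}, $\Holant(\F_\omega)$ is \#P-hard on general graphs for every $\omega$.

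\end{document}
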